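# Strange non-chaotic attractors in the Arnold family at arbitrarily weak forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quasi-periodically forced Arnold circle map has no forcing threshold for strange non-chaotic attractors. For every Diophantine frequency, every nonlinearity $0<a<1$ and every sufficiently small non-zero forcing, they occur for a set of drifts of Hausdorff dimension one, whose rotation numbers have positive measure. They accumulate on the boundary of any prescribed rational tongue, although the saddle-node bifurcation there is smooth. The proof is based on a fibered parabolic renormalization.

## 1. Introduction

This paper studies the quasi-periodically forced Arnold map
$$
F(\theta,x)=\Big(\theta+\alpha,\;x+\tau+\frac a{2\pi}\sin2\pi x+b\cos2\pi\theta\Big),\qquad 0<a<1. \tag{1.1}
$$
Here $\tau$ is the drift, $a$ is the nonlinearity and $b$ is the forcing. The frequency $\alpha$ is Diophantine: $\|k\alpha\|_{\mathbb T}\ge\kappa'|k|^{-\nu}$ for $k\neq0$, with $\kappa'>0$ and $\nu\in\mathbb N$. We use the same letter for the map of $\mathbb T^2$ and its lifts, and write $F^m_\theta$ for the fiber maps of its iterates.

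The fibered rotation number $\rho=\lim(F^m_\theta(x)-x)/m$ exists, and is continuous and non-decreasing in $\tau$ [H]. By subadditivity, every measurable $x(\cdot)$ satisfies
$$
\Big|\int_{\mathbb T}\big(F^m_\theta(x(\theta))-x(\theta)\big)\,d\theta-m\rho\Big|\le1. \tag{1.2}
$$
The *exponent* of an invariant measure is the integral of $\log\partial_xF_\theta$. A *strange non-chaotic attractor* (SNA) is a measurable, finitely-valued invariant graph which carries an ergodic measure of negative exponent and is not almost everywhere equal to a continuous graph. A *strange repeller* is an SNA of $F^{-1}$.

For projective actions of analytic $\mathrm{SL}(2,\mathbb R)$ cocycles, weak forcing is well understood. By Eliasson's theorem [E], all cocycles near the constants are almost reducible, and the size of the neighborhood does not depend on $\rho$. These cocycles have no SNA, and they are reducible whenever $(\alpha,\rho)$ is Diophantine. Karaliolios, Xu and Zhou [KXZ] showed by fibered Anosov–Katok constructions that this regime still contains many irregular phenomena. Their examples have zero exponent and come from Liouvillean rotation numbers. We ask whether the nonlinear family (1.1) has such a regime.

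### 1.1. Absence of a forcing threshold

Call a drift $\tau$ *strange* if the following hold.

1. The vector $(\alpha,\rho)$ is Diophantine.
2. For some $\lambda>0$, every ergodic measure has exponent outside $(-\lambda,\lambda)$, and $\limsup\frac1m\log\partial_xF^m_\theta(x)\le-\lambda/2$ for Lebesgue almost every $(\theta,x)$.
3. $F$ has an SNA and a strange repeller.

**Theorem 1.1.** *Let $\alpha$ be Diophantine, $0<a<1$ and $P/Q\in\mathbb Q$. Let $\tau_*(b)$ be the right endpoint of the tongue $\{\tau:\rho=P/Q\}$. There is $b_0>0$ such that, for every $0<|b|<b_0$ and every $\epsilon>0$, the strange drifts in $(\tau_*(b),\tau_*(b)+\epsilon)$ form a set of Hausdorff dimension one. Their rotation numbers contain a set of positive Lebesgue measure.*

By symmetry, the same holds at left endpoints.

SNAs were found numerically in (1.1) by Ding, Grebogi and Ott [DGO] and by Feudel, Kurths and Pikovsky [FKP]. In the numerical picture they require large nonlinearity and forcing. They are seen beyond the non-smooth part of the boundary of a tongue, while the smooth part leads to quasi-periodic motion [OWGF]. In Theorem 1.1 the bifurcation at $\tau_*(b)$ is smooth: it takes place on an analytic invariant curve.

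The closest rigorous results are due to Jäger [J1, J2], following Young [Y] and Bjerklöv [B] in the linear case. He obtains SNAs on parameter sets of positive measure for families with strong built-in hyperbolicity. These include the Arnold map with forcing $\frac1\pi\arctan(b\sin2\pi\theta)$ and $b$ large. Our family has no large parameter, and no freedom is left to perturb it.

**Remark 1.1.** We do not prove that the strange drifts themselves have positive Lebesgue measure, and we give no numerical value for $b_0$.

### 1.2. Consequences for almost reducibility

Say that $F$ is *almost reducible* if the $C^1$ closure of its class under fibered $C^1$ conjugacies contains a map whose fiber maps do not depend on $\theta$.

**Corollary 1.1.** *Let $\alpha$ be Diophantine and $0<a<1$. Let $I$ be any open interval on which the rotation number of the unforced Arnold map is not constant. For every sufficiently small $b\ne0$, the interval $I$ contains a set of strange drifts of Hausdorff dimension one. At these drifts $F$ is not almost reducible.*

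Since $a$ can also be arbitrarily small, Eliasson's theorem has no counterpart for (1.1). The local linearization theorems for forced circle maps and flows, such as those of Herman [H] and Krikorian, Wang, You and Zhou [KWYZ], have a smallness condition which depends on $\rho$. For (1.1) this dependence cannot be removed.

### 1.3. Some comments on the proofs

The constructions of [KXZ] use conjugations which are large because the cocycle is nearly parabolic. We also work next to a parabolic map. There the nonlinear problem has an invariant which Möbius maps lack: the transition map between Fatou coordinates, or Mather invariant (see [NPT]).

Just outside a tongue, orbits pass slowly through a gate. As in the parabolic implosion of Douady and Lavaurs [D, L], the return maps converge. They keep a definite nonlinearity and a definite forcing, while their frequency $\eta$ can be made arbitrarily small (§3). The resulting slow-fast system has expansion and contraction of size $e^{c/\eta}$, as for the canards of [GI]. We arrange that an attracting slow curve meets a repelling one, and a second Mather invariant makes the intersection transverse (§5). A multiscale argument then propagates the hyperbolicity (§4). It uses parameter exclusion in the spirit of [Y, B, J2], but tracks only the sign of each intersection and allows polynomially many of them.

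Three non-degeneracy conditions are needed: for the parabolic points, for the Mather invariant, and for the renormalized forcing. In §2 we verify them for all $a$ and $\alpha$. The arguments there adapt Epstein's treatment of maps of finite type [Ep] and Thurston's pullback method.

## 2. Two lemmas from complex dynamics

Let $k$ be an analytic diffeomorphism with $k>\mathrm{id}$ on $J=(\xi_0,\xi_1)$, whose endpoints are parabolic fixed points with $k''\ne0$. There are an attracting Fatou coordinate $\psi$ at $\xi_1$ and a repelling parametrization $\chi$ at $\xi_0$, satisfying
$$
\psi\circ k=\psi+1,\qquad k\circ\chi=\chi(\cdot+1);
$$
see [M, §10]. We take them real on the real line. The *transition map* $\psi\circ\chi:\mathbb R\to\mathbb R$ is a lift of a circle diffeomorphism.

Let $\mathcal C$ be the class of lifts $h$ of analytic circle diffeomorphisms, other than translations, with the following property. The map $h$ extends holomorphically to a domain $U\supset\mathbb R$, invariant under $z\mapsto z+1$ and $z\mapsto\bar z$, and it is a covering over the complement of a set $\mathcal S=\{z_0,\bar z_0\}+\mathbb Z$.

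The unforced map $f(z)=z+\tau+\frac a{2\pi}\sin2\pi z$ belongs to $\mathcal C$. Indeed, it has two conjugate critical points modulo $1$. It has no finite asymptotic value, because $|f|\to\infty$ in every vertical strip, and uniformly on the lines $\operatorname{Re}z=\pm(j+\frac14)$ as $j\to\infty$.

**Lemma 2.1.** *Let $h\in\mathcal C$ and let $p/q$ be in lowest terms. Suppose that $k=h^q-p$ satisfies $k\ge\mathrm{id}$ on $\mathbb R$ and has a real fixed point. Then the real fixed points of $k$ form a single cycle of $h$ modulo $1$, and $k''>0$ at these points. The orbits of $\mathcal S$ converge to this cycle through its attracting petals. The transition map between two consecutive fixed points belongs to $\mathcal C$.*

*Proof.* We use twice the fact that an injective holomorphic map on the complement of a closed discrete subset of $\mathbb C$ is Möbius.

The map $k$ is a covering over the complement of the discrete set $\mathcal S_q=\bigcup_{j<q}h^j(\mathcal S)$, where images are taken when defined. If $k=\mathrm{id}$ on $\mathbb R$, the component of its domain containing $\mathbb R$ contains $\mathbb C\setminus\mathcal S_q$, and $h$ is injective there. Then $h$ is a translation, which is excluded. So each real fixed point has finite even multiplicity $2m$. It has $2m-1$ attracting directions, one of them real.

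Every attracting direction attracts a point of $\mathcal S_q$. Otherwise the inverse Fatou coordinate could be lifted repeatedly through $k$, giving a univalent entire function which omits the fixed point. By symmetry, a cycle of real directions attracts both $z_0$ and $\bar z_0$. Hence there is only one cycle of attracting directions. This proves all assertions except the last.

Let $\mathcal B$ be the basin of $\xi_1$ under $k$, and let $\mathcal P$ be the forward $h$-orbit of $\mathcal S$. Extend $\psi$ to $\mathcal B$, and $\chi$ as far as possible, by their functional equations. We claim:

> $(*)$ If $W\subset\mathcal B\setminus\mathcal P$ is a simply connected domain and $\chi(t)\in W$, then $\chi$ has an inverse branch on $W$ through $t$.

Indeed, there are inverse branches $\phi_j$ of $k^j$ on $W$ sending $\chi(t)$ to $\chi(t-j)$. They omit $\xi_0+\mathbb Z$, and $\chi(t-j)\to\xi_0$. By the theorems of Montel and Hurwitz, $\phi_j\to\xi_0$ locally uniformly. These backward orbits therefore enter the repelling petal, and $\chi^{-1}\circ\phi_j+j$ gives the required branch.

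The set $\mathcal S'=\psi(\mathcal P\cap\mathcal B)+\mathbb Z$ has the form $\{z_1,\bar z_1\}+\mathbb Z$. On a disc disjoint from $\mathcal S'$ all inverse branches of $\psi$ exist, by pulling back from the petal, and their images avoid $\mathcal P$. By $(*)$, the map $\psi\circ\chi$ is a covering over $\mathbb C\setminus\mathcal S'$. Restrict it to the component of its domain containing $\mathbb R$.

If it were a translation, $\chi$ would be injective on the complement of a discrete set, hence Möbius. This is impossible, since $\chi(-\infty)=\xi_0\ne\xi_1=\chi(+\infty)$. ∎

From now on, $f$ is the unforced map at the right endpoint $\tau_0$ of its tongue $P/Q\in[0,1)$, written in lowest terms. Lemma 2.1 applies to $g=f^Q-P$. We keep the notation $J,\psi,\chi$ for this map, and put $h=\psi\circ\chi\in\mathcal C$.

Let $\omega=e^{2\pi i\alpha}$. Removing the forcing to first order means solving
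$$
\omega\,v\circ f-f'v=1. \tag{2.1}
$$
The equations for the jets of $v$ along the cycle are triangular, and they are solvable since $\omega^Q\ne1$. So there is a trigonometric polynomial $v_0$ for which $E=\omega v_0\circ f-f'v_0-1$ vanishes to fourth order on the cycle. Put
$$
v_+=v_0+\sum_{j\ge0}\omega^j\frac{E\circ f^j}{(f^{j+1})'},\qquad
v_-=v_0-\sum_{j<0}\omega^j\frac{E\circ f^j}{(f^{j+1})'}. \tag{2.2}
$$
The terms are $O(j^{-2})$, and both functions are analytic solutions of (2.1) on the real line minus the cycle.

The function $v_+$ is meromorphic on the basin of the cycle, with poles only at precritical points. In attracting sectors, $v_+-v_0$ vanishes to third order at the cycle. The function $v_-\circ\chi$ is holomorphic on a left half-plane, and (2.1) extends it to an entire function.

**Lemma 2.2.** *The functions $v_+$ and $v_-$ do not coincide on $J$.*

*Proof.* Suppose they do. We first show that $v_+$ is finite at the critical points of $f$.

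The postcritical set $\mathcal P$ contains no critical point. Otherwise, by symmetry, a critical point would be periodic modulo $1$, contrary to Lemma 2.1. The component of $\mathcal B$ containing $J$ contains a critical point $z_*$ of $g$, by the lifting argument in the proof of that lemma. Then $z_*\notin\mathcal P$. Join $z_*$ to $J$ by a path in $\mathcal B\setminus\mathcal P$. By $(*)$, $z_*\in\chi(U)$, where $U$ is the domain of $h$.

On $U$ we have $v_+\circ\chi=v_-\circ\chi$, so $v_+$ is finite at $z_*$, and likewise at $\bar z_*$. Finiteness propagates forward by (2.1). Thus $v_+$ is finite at both critical points of $f$.

Choose a forward invariant, $1$-periodic open set $\Omega$ in the basin, which contains the critical values and absorbs every orbit of the basin. Modulo $1$, it can be made of small attracting sectors and finitely many small discs, on which $v_+$ is holomorphic.

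There is a bounded, periodic Lipschitz function $V$ on $\mathbb C$ with $V=v_+$ on $\Omega$ and $\bar\partial V=0$ almost everywhere outside the basin. To construct it, take a rational function of $e^{2\pi iz}$ which is bounded at both ends of the cylinder, has its poles in the basin, and equals $v_0$ on the cycle. Smooth it near its poles. Then glue it to $v_+$ by a cutoff supported in slightly larger sectors and discs.

Put $TV=(\omega V\circ f-1)/f'$. This function equals $v_+$ on $f^{-1}(\Omega)$, which contains $\Omega$ and the critical points. So $TV$ is bounded, periodic and locally Lipschitz, and $|\bar\partial TV|=|\bar\partial V|\circ f$. Iterating, we see that the functions $\bar\partial T^jV$ are uniformly bounded and tend to zero almost everywhere. For $z,z'\in\Omega$, the Cauchy–Pompeiu formula on the cylinder gives
$$
v_+(z)-v_+(z')=\int_{\mathbb C/\mathbb Z}\bar\partial T^jV(\zeta)\,\big(\cot\pi(z-\zeta)-\cot\pi(z'-\zeta)\big)\,dA(\zeta).
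$$
The kernel is integrable, so the right side tends to zero. Thus $v_+$ is constant on $\Omega$. This contradicts (2.1), because $f'$ is not constant. ∎

## 3. The fibered parabolic renormalization

Let $\tilde g=F^Q-P$, where integers are subtracted in the $x$ variable. The following normal form is standard; its proof is in the appendix.

**Lemma 3.1.** *There are even analytic functions $\tau_*(b)$ and $\kappa(b)>0$, with $\tau_*(0)=\tau_0$, such that the following holds for $\tau=\tau_*(b)+\kappa(b)\varepsilon^2$ and small complex $b,\varepsilon$. A fibered analytic change of coordinates near $x=\xi_1$, depending analytically on $(b,\varepsilon^2)$, brings the fiber maps of $\tilde g$ to the form*
$$
y\mapsto y+(\varepsilon^2+y^2)(1+c(b)y)+O(|\varepsilon|^4+|y|^4).
$$
*For $\varepsilon=0$ the curve $y=0$ is invariant.*

We will see in §5 that $\tau_*(b)$ is the endpoint in Theorem 1.1.

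Choose $Q'\ge0$ and $P'$ with $Q'P-P'Q=-1$, so that $f^{Q'}-P'$ sends $\xi_1$ to $\xi_0$. Define
$$
\varepsilon=\frac\pi{n-\sigma},\qquad L_n=(F^{Q'}-P')\circ\tilde g^{\,n},\qquad N'=Qn+Q'.
$$
Thus $\sigma$ is a rescaled drift, with $d\tau/d\sigma\asymp n^{-3}$.

**Proposition 3.1.** *Let $K\subset J$ be a compact interval and $\sigma_0\in\mathbb R$. For large $n$, the fiber maps of $L_n$ are uniformly bounded on a fixed complex neighborhood of the set $\{(\theta,x,\sigma,b)\}=\mathbb T\times K\times\{\sigma_0\}\times\{0\}$. At its real points,*
$$
n^{-C}\le\partial_xF^j_\theta(x)\le n^C\qquad(0\le j\le N'). \tag{3.1}
$$
*At $b=0$, with a suitable normalization of $\chi$, they converge to $L(x)=\chi(\psi(x)+\sigma)$. If $N'\alpha\to\beta$ modulo $1$, then at $b=0$*
$$
\partial_bL_n\longrightarrow\operatorname{Re}\Big(e^{2\pi i\theta}\big[e^{2\pi i\beta}\,v_-\circ L-L'\,v_+\big]\Big). \tag{3.2}
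$$

*Proof.* Write $y=-\varepsilon\cot\varepsilon t$. One step of $\tilde g$ increases $t$ by $1-(1-c)y+O(|\varepsilon|^2+|y|^2)$. Hence it increases
$$
\Psi=t-(1-c)\log\frac{\sin\varepsilon t}{\varepsilon}
$$
by $1+O(|\varepsilon|^2+|y|^2)$.

For $b=\varepsilon=0$ and $x\in K$, the value $\Psi_m$ at the $m$-th iterate satisfies $\Psi_m-m\to\psi(x)$. Fix a large $m$. Then choose the complex neighborhood so small that $\Psi_m=m+O(1)$ on it for large $n$.

Put $j^*=\min(j,n-j)$ and recall that $\pi/\varepsilon=n-\sigma$. Induction gives, for $m\le j\le n-m$,
$$
\Psi_j-\Psi_m=j-m+O(1/m),\qquad t_j=j+O(\log j^*),\qquad|\varepsilon|+|y_j|\asymp1/j^*.
$$
Indeed, the first estimate implies the other two, and the third makes the errors in the first summable. Only boundedly many iterates remain after time $n-m$, which proves boundedness.

For $b=0$, the repelling Fatou coordinate at time $n-m$ equals $\psi(x)+\sigma-m$, up to an error which tends to zero as $n\to\infty$ and then $m\to\infty$. This gives the limit $L$.

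The derivative of one step is $\frac{\varepsilon^2+y_{j+1}^2}{\varepsilon^2+y_j^2}\big(1+O(\varepsilon^2+y_j^2)\big)$. Hence $\partial_x\tilde g^{\,j}\asymp(j^*)^{-2}$ in the same range of $j$, which gives (3.1).

Since $\tau_*$ and $\kappa$ are even, $\partial_bL_n$ at $b=0$ can be computed at fixed $\tau$. Let $(x_j)$ be the orbit of $x$ under the unforced map $f_\tau$. The derivative is the real part of
$$
e^{2\pi i\theta}\sum_{0\le j<N'}\omega^j\,\frac{(f_\tau^{N'})'(x)}{(f_\tau^{j+1})'(x)}.
$$
Solving the jet equations once more, choose a trigonometric polynomial $v_1$ such that $v=v_0+(\tau-\tau_0)v_1$ satisfies
$$
1=\omega v(x_{j+1})-f_\tau'(x_j)v(x_j)-E_\tau(x_j),\qquad E_\tau=O\big(\varepsilon^4+\operatorname{dist}(\cdot,\text{cycle})^4\big).
$$
Multiply the $j$-th term of the sum by this identity. The terms with $v$ telescope. The terms with $E_\tau$ are $O\big((1+\min(j,N'-j))^{-2}\big)$. By dominated convergence, the two halves of their sum give the two series in (2.2). This is (3.2). ∎

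For irrational $\beta\in(0,1)$, let $l_1\ge2$ be the least integer for which there is $m_1\in\mathbb Z$ with
$$
\beta':=l_1\beta-m_1\in(0,\beta).
$$

**Proposition 3.2.** *There are $q\ge2$, $\sigma_0\in\mathbb R$, an irrational $\beta\in(0,1)$, a point $\bar x\in J$ and a sequence $n\to\infty$ for which the commuting maps*
$$
H=L_n,\qquad G=\tilde g^{-1}\circ L_n^q
$$
*have the following properties.*

1. *The base translations of $G$ and $H$ are $\eta$ and $\beta_n=\beta+\eta/q$, where $\eta\to0^+$ and $n\le\eta^{-C}$. The numbers $\beta_n/\eta$ and $(l_1\beta_n-m_1)/\eta$ converge modulo $1$ to the same irrational number.*
2. *The fiber maps converge to limits $G_\infty,H_\infty$ on a complex neighborhood of $\mathbb T\times K\times\{\sigma_0\}\times\{0\}$, where $K\subset J$ is as large a compact interval as we wish.*
3. *At $(\sigma,b)=(\sigma_0,0)$ the limits $G_0,H_0$ satisfy $\mathrm{id}\le G_0<H_0$. The fixed points of $G_0$ are the points $H_0^l(\bar x)$, $l\in\mathbb Z$. They have $G_0''>0$, and the transition map between consecutive ones is not a translation.*
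4. *At $(\sigma_0,0)$ we have $\partial_\sigma G_\infty>0$ and $\partial_bG_\infty(\theta,\bar x)=\operatorname{Re}(\mathfrak m e^{2\pi i\theta})$ with $\mathfrak m\ne0$.*

*Proof.* By Lemma 2.2 and (2.1), the zeros of $v_--v_+$ in $J$ form finitely many $g$-orbits. Take $q\ge2$ larger than their number. The map $\chi$ conjugates $h+\sigma$ to $L$, and the unit translation to $g$. Let $\sigma_0$ be the largest $\sigma$ for which $h+\sigma$ has rotation number $1/q$. Then (3) follows from Lemma 2.1 applied to $h+\sigma_0$. The inequality $G_0<H_0$ holds because $H_0^{-1}G_0$ has translation number $-1/q$ in this coordinate. Clearly $\partial_\sigma L>0$.

Suppose that $N'\alpha\to\beta$, where $q\beta\equiv Q\alpha$ modulo $1$. By (2.1), the $b$-derivative of $\tilde g$ has the form (3.2), with $g$, $Q\alpha$, $v_+$ in place of $L$, $\beta$, $v_-$. Apply the chain rule at a fixed point $\bar x$ of $G_0$. Since $G_0'(\bar x)=1$, the boundary terms cancel, and
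$$
\mathfrak m=\sum_{j=1}^qe^{2\pi ij\beta}\,\frac{(v_--v_+)(L^j\bar x)}{(L^j)'(\bar x)}.
$$
The points $L^j\bar x$ lie in distinct $g$-orbits, so some summand is non-zero. The $q$ possible values of $\beta$ give a discrete Fourier transform of these summands. We choose one for which $\mathfrak m\ne0$.

The numbers $\beta$ and $\beta'$ are rationally independent. So there are numbers $\hat\eta\to0^+$ along which $\beta/\hat\eta+1/q$ and $\beta'/\hat\eta+l_1/q$ tend to the same irrational modulo $1$. Since $Q\alpha$ is Diophantine, there is $n\in[\hat\eta^{-1},\hat\eta^{-C}]$ with $\|N'\alpha-\beta-\hat\eta/q\|_{\mathbb T}\le\hat\eta^3$. This gives (1). Montel's theorem gives (2) along a subsequence. ∎

## 4. A criterion for strange attractors

This section is independent of §§2–3. We assume $|b|\le1$ and $|\tau|\le2$.

A *weighted orbit* is an orbit $(\theta_j,x_j)$ of $F$ with positive weights satisfying $w_{j+1}=w_j/\partial_xF_{\theta_j}(x_j)$. The weights play the role of the square of a solution of a Schrödinger equation. For a segment $[i,k]$ put
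$$
A=\sum_{i<j\le k}w_j\,\partial_\theta F_{\theta_{j-1}}(x_{j-1}),\qquad B=\sum_{i<j\le k}w_j.
$$
For any variation of the segment, the chain rule reads
$$
w_k\,dx_k-w_i\,dx_i=A\,d\theta+B\,d\tau. \tag{4.1}
$$

Fix an exponent $p$, and for a scale $r$ put $M=r^p$. An *arc of sign $\pm$* is a $C^1$ graph $\tau=t(\theta)$, over an interval of length at most one, with $\mp t'\in[1/M,M]$.

Consider a family of $\tau$-intervals of length at most $\delta$, called *rows*. Write $I^+$ for the closed $\delta$-neighborhood of a row $I$. The family is *$(r,\delta)$-good with constants $c,\lambda$* if there are sets $Z^\pm(I)\subset\mathbb T$, with union $Z(I)$, satisfying the following three conditions.

* **(G)** There are at most $M$ arcs of each sign, the same for all rows, such that $Z^\pm(I)\times I^+$ lies within $M\delta$ of the arcs of sign $\pm$.
* **(S)** If $\tau\in I^+$ and a weighted segment has $\theta_j\notin Z^\mp(I)$ for $i\le j\le k$, then
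$$\pm A\ge cB-M\delta^{-1}(w_i+w_k).$$
* **(R)** If $\tau\in I^+$ and $\theta_0\notin Z(I)$, then every weighted orbit over $\theta_0$ has $w_0\le e^{-\lambda r}\max_{|j|\le r}w_j$.

Given integers $\Lambda$ and $r_0$, set
$$
\gamma=2\nu+10,\qquad r_{n+1}=r_n^\Lambda,\qquad M_n=r_n^p,\qquad\delta_n=r_{n+1}^{-\gamma}.
$$

**Proposition 4.1.** *There is $p_*(\nu)$ with the following property. Let $p\ge p_*$ and $\Lambda\ge100p$, and let $r_0$ be large in terms of $\alpha,a,p,\Lambda$. Suppose that an interval $X_0$ is partitioned into rows of length $\delta_0$ which are $(r_0,\delta_0)$-good, and that*
$$
c_0\ge2/M_0,\qquad\lambda_0r_0\ge(\log r_0)^2,\qquad|\rho(X_0)|\ge1/M_0.
$$
*Then the strange drifts in $X_0$ have Hausdorff dimension at least $1-p/\Lambda$, and their rotation numbers contain a set of positive measure.*

We may assume $c_0\le1$. The first step is a Wegner-type estimate.

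**Lemma 4.1.** *In an $(r,\delta)$-good family with $c\ge1/M$, each $Z(I)$ is covered by $2M$ intervals of length $CM^2\delta$, and $|\rho(I)|\le CM^5\delta$.*

*Proof.* The first assertion follows from (G). On a segment avoiding $Z(I)$, adding the two inequalities (S) gives
$$
B\le M^2\delta^{-1}(w_i+w_k). \tag{4.2}
$$
Let $\tau$ cross $I$ while $x_i$ decreases at speed $M^2/\delta$. By (4.1), $x_k$ increases at speed at most $M^2/\delta$. So, over such a segment, an orbit at the right end of $I$ gains at most $CM^2$ on an orbit at the left end, whatever the length of the segment. Visits to $Z(I)$ have frequency at most $CM^3\delta$, and the estimate follows. ∎

**Lemma 4.2.** *Suppose that non-overlapping rows of length $\delta_n$ are $(r_n,\delta_n)$-good, with $c_n\ge1/M_0$ and $\lambda_nr_n\ge(\log r_n)^2$. One can discard at most $Cr_{n+1}M_n^4$ rows so that the following holds for every $\delta\in[\delta_{n+2},\delta_{n+1}]$. Any family of subintervals of length at most $\delta$ of the remaining rows is $(r_{n+1},\delta)$-good, with*
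$$
c_{n+1}=c_n-\frac1{r_{n+1}},\qquad\lambda_{n+1}=\lambda_n\Big(1-\frac{C(\Lambda,\nu)}{\log r_n}\Big).
$$

*Proof.* Write $r=r_{n+1}$ and $\Gamma=M_n/\delta_n\le r^{\gamma+1}$. Let $Z^\pm$ denote the sets of stage $n$. By Lemma 4.1 and the Diophantine condition, an orbit visits $Z(I)$ at most $2M_n$ times in any $5r$ consecutive steps.

*Exclusion.* Discard $I$ if $Z^+(I)+j\alpha$ comes within $\delta_n$ of $Z^-(I)$ for some $|j|\le10r$. Two arcs of opposite signs are $CM_n\delta_n$-close only over a bounded number of $\tau$-intervals of length $CM_n^2\delta_n$. This gives the stated number of rows.

*Resonances.* Call $(\theta,\tau)$ *resonant* if some weighted orbit with $\theta_0=\theta$ has
$$
\max(w_i,w_k)\le\delta w_j\quad\text{for some }-2r\le i<j<k\le2r.
$$
By (4.2) at stage $n$, the window $[-2r,2r]$ must then visit $Z(I)$. For a remaining row it visits just one of $Z^\pm(I)$, and this gives the resonance a sign. For a new row $I'\subset I$, let $Z^\pm_{\rm new}(I')$ be the set of $\theta$ which are resonant with sign $\pm$ for some $\tau\in I'^+$.

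*Proof of (G).* Divide $\mathbb T$ into intervals $\Theta$ of length $\delta_n$. Suppose that $\theta\in\Theta$ is resonant with sign $+$; the other sign is symmetric. By the exclusion, (S) holds with sign $+$ on all subsegments of $[-2r,2r]$, throughout $\Theta\times I^+$.

Move $i$ to the minimum of $w$ on $[i,j]$, and $k$ to its minimum on $[j,k]$. An interval of radius $r^{-2}$ about $x_i$ then has images of length $O(r^{-2})$ up to time $j$. By induction the distortion is bounded, and the image at time $j$ has length $O(r^{-2}\delta)$. The same holds backward from $x_k$. Hence there are $u,u'\in r^{-2}\mathbb Z$ such that
$$
\Phi(\theta,\tau)=F^{j-i}_{\theta+i\alpha}(u+\Gamma\theta)-F^{j-k}_{\theta+k\alpha}(u'-\Gamma\theta)
$$
satisfies $|\Phi|\le\delta$ at the resonant point. Since $\partial_\tau\Phi\ge1$, that point lies within $\delta$ of the graph $\{\Phi=0\}=\{\tau=t(\theta)\}$.

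Inside $\Theta\times I^+$, (4.1) and (S) give
$$
-t'=\frac{A+\Gamma(w_i+w_k)}B\in[c_n,\,C\Gamma].
$$
So the graph meets this rectangle in a single arc of sign $+$. Normalize $x_i\in[0,1]$. The number of choices of $I,\Theta,i,j,k,u,u'$ is then at most a power of $r$ whose exponent depends only on $\nu$. This proves (G).

*Proof of (R).* Let $\theta_0$ be non-resonant. Start at site $0$ and repeat the following round. If the current site is a visit to $Z(I)$, move to the nearest non-visit on the left or on the right. By non-resonance, one of these moves multiplies the weight by at least $\delta$. Then use (R) at stage $n$ to multiply the weight by at least $e^{\lambda_nr_n}$.

Each round passes at most $r_n+1$ non-visits. So at least $(r-2M_n)/(r_n+1)-2$ rounds take place inside $[-r,r]$. Since $\log(1/\delta)\le\gamma\Lambda^3\log r_n$, this proves (R) with the stated $\lambda_{n+1}$. In particular $\lambda_{n+1}r\ge\sqrt r$.

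*Proof of (S).* Let $[i,k]$ avoid $Z^-_{\rm new}(I')$. Cut it at its visits to $Z^-(I)$ and apply (S) at stage $n$ between them. This gives
$$
A\ge c_nB-C\Gamma\Big(w_i+w_k+\sum_{\text{visits }j}w_j\Big).
$$
Every site of $[i,k]$ within $2r$ of a visit is non-resonant: sign $+$ is ruled out by the exclusion, and sign $-$ by assumption.

By the new (R), the visits at distance at least $r$ from both ends contribute at most $3re^{-\sqrt r}(w_i+B)$. There are at most $2r$ other visits. If $k-i\le2r$, non-resonance gives $w_j\le\delta^{-1}(w_i+w_k)$ for each of them. Otherwise, say $j<i+r$. Then
$$
w_j\le\delta^{-1}(w_i+w_{i+r}),\qquad w_{i+r}\le e^{-\sqrt r}(w_i+B).
$$
Altogether,
$$
A\ge\big(c_n-Cr\Gamma\delta^{-1}e^{-\sqrt r}\big)B-Cr\Gamma\delta^{-1}(w_i+w_k).
$$
This is (S) with sign $+$, and the other sign is symmetric. ∎

*Proof of Proposition 4.1.* Iterate Lemma 4.2, subdividing the remaining closed rows into rows of length $\delta_{n+1}$. For large $r_0$ we keep $c_n\ge1/M_0$ and $\lambda_n\ge\lambda:=\lambda_0/2$. Let $X_\infty$ be the compact set which survives.

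By Lemma 4.1, the rows discarded at stage $n$ have $d\rho$-measure at most $Cr_{n+1}M_n^9\delta_n\le r_{n+1}^{2-\gamma}$. Hence $X_\infty$ has positive $d\rho$-measure. The map $\rho$ sends $d\rho$ to Lebesgue measure. So we may remove the $d\rho$-null set on which $(\alpha,\rho)$ is not Diophantine, and the remaining set $X$ has $|\rho(X)|>0$.

Let $I$ be an interval of length $\delta\in[\delta_{n+1},\delta_n]$, with $n\ge1$. By Lemmas 4.2 and 4.1, the $d\rho$-measure of $I\cap X$ is at most $CM_n^5\delta\le C\delta^{1-p/\Lambda}$. The mass distribution principle gives $\dim_HX\ge1-p/\Lambda$.

It remains to show that each $\tau\in X$ is strange. By the Borel–Cantelli lemma, for almost every $\theta$ and all large $n$, condition (R) of stage $n$ holds at all sites $|j|\le r_{n+1}^3$. Every invariant measure projects to Lebesgue measure. So (R) at site $0$ and Birkhoff's theorem show that every ergodic measure has exponent outside $(-\lambda,\lambda)$.

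Take such a $\theta$ and normalize $w_0=1$. Given a large $m$, choose $n$ with $r_n^2\le m<r_{n+1}^2$. Apply (R) repeatedly from site $m$ until we are within $r_n$ of $0$ or $2m$. This gives
$$
\log w_m\le\max(0,\log w_{2m})-\lambda m+O(\sqrt m).
$$
Since $\int w_m^{-1}dx_0=1$, almost every $x_0$ has $w_m\ge m^{-2}$ for all large $m$. Then $\log w_{2m}\ge\lambda m-O(\sqrt m)$, which completes property 2.

Every $F^m_\theta$ has a point of derivative one. Limits of the empirical measures of such points have exponent zero, so there are ergodic measures with exponents of both signs. An ergodic measure of a $C^2$ skew product with negative fiber exponent is carried by finitely many points in each fiber [RW]. We apply this to $F$ and $F^{-1}$. Neither graph is almost everywhere equal to a continuous one, since a continuous invariant graph forces $\rho\in\mathbb Q+\mathbb Q\alpha$. ∎

## 5. Strange attractors at weak forcing

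We now verify the hypotheses of Proposition 4.1 for the maps $G,H$ of Proposition 3.2. They differ by integer translations from $F^N$ and $F^{N'}$, where $N=qN'-Q>N'$. Subscripts $x,\theta,\sigma$ on $G$ denote partial derivatives of its fiber map, and $D=G(\theta,x)-x$ is its displacement.

### 5.1. The slow-fast return map

Fix a small $s_0>0$, and call $\{|x-\bar x|\le s_0\}$ the *strip*. For $(\sigma,b)$ near $(\sigma_0,0)$ and $n$ large or infinite, $D$ is uniformly convex in $x$ on the strip. Let $\mu(\theta,\sigma)$ be its minimum, attained at $\hat x(\theta,\sigma)$. For $n=\infty$ we have, in $C^2$ with respect to $\theta$,
$$
\mu=\mu_0(\sigma)+b\operatorname{Re}(\mathfrak me^{2\pi i\theta})+O\big(b^2+|b||\sigma-\sigma_0|\big),\qquad\mu_0(\sigma_0)=0<\mu_0'(\sigma_0).
$$
So for small $b\ne0$ the set $\{\mu\le0\}$ is an arc $[\theta_-,\theta_+]$, which shrinks continuously from the whole circle to a point as $\sigma$ increases. We call it the *wall*. Choose $\sigma_1=\sigma_0+O(b)$ at which
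$$
\theta_+=\theta_-+\beta. \tag{5.1}
$$
There $\partial_\theta\mu(\theta_-)<0<\partial_\theta\mu(\theta_+)$.

By (5.1) and commutation, $G_\infty(\theta_+,\cdot)$ has two consecutive non-degenerate parabolic fixed points,
$$
x^u=\hat x(\theta_+)<x^s=H_\infty(\theta_-,\hat x(\theta_-)).
$$
Let $t^u,t^s$ be their Fatou coordinates on $(x^u,x^s)$, and put $X^u=dx/dt^u$ and $X^s=dx/dt^s$.

If the vector $D$, taken at distance $s$ from $x^u$, is pushed forward by iterates of this map, the result is $X^u(1+O(s))$. Indeed, each step distorts $D$ by a factor $1+O(D)$, and the displacements along the backward orbit sum to $O(s)$. The same holds for $X^s$ in reverse time. These estimates are uniform in $b$. So Proposition 3.2(3) shows that, for small $b$,
$$
\Delta=t^u-t^s\quad\text{is not constant.} \tag{5.2}
$$

This fixes $b_0$. From now on $0<|b|<b_0$ is fixed, constants may depend on $b$, and $o(1)$ refers to $n\to\infty$. We write $\mathrm{poly}$ for a quantity bounded by $\eta^{-C}$.

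Let $\Sigma$ be the half-open region between the line $x=\bar x-s_0$ and its $H$-image, and call $H^l\Sigma$ *level $l$*. The map $G$ moves this line up, but less far than $H$ does. Hence their translation numbers satisfy $0\le\rho_G\le\rho_H$. The maps $G,H$ generate the same group as $F$ and $x\mapsto x+1$, so $N\rho_H-N'\rho_G=\pm1$. It follows that
$$
\rho_H\ge1/N. \tag{5.3}
$$
Thus the levels tile $\mathbb T\times\mathbb R$.

We read a $G$-orbit in $\Sigma$ by applying $H^{-1}$ whenever it leaves. In this way every $F$-orbit becomes a two-sided sequence of *returns* to $\Sigma$, separated by $N$ or $N-N'$ steps. By (3.1), the weights between two returns agree with those at the returns up to a factor $\mathrm{poly}$. In the original phase, the walls of level $l$ lie over $[\theta_-,\theta_+]+l\beta_n+\mathbb Z$.

Put $y=x-\hat x(\theta,\sigma)$. An orbit enters each level inside the strip, with $y<0$. Once it leaves the strip, it reaches the next level in boundedly many returns. In the strip, $\log G_x$ has the sign and the size of $y$, and
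$$
y_{j+1}-y_j=\mu(\theta_j)+a_jy_j^2+O(\eta),\qquad a_j\asymp1. \tag{5.4}
$$

Let $\sigma=\sigma_1+o(1)$. The *core* is the wall of $G$ shortened by $\eta^{2/3}$ at each end. A *run* is a maximal string of returns in the strip with $\theta$ in the core. The strings between runs are *transits*.

Since $\beta$ is irrational, there is $l_0$ such that every phase lies in the middle third of a wall in one of any $l_0$ consecutive levels. Fix $d>0$ such that the points $j\beta$, $|j|\le4l_0+l_1+2$, are more than $20d$ apart modulo $1$. A run is *long* if $\theta$ advances by at least $d$ along it.

**Lemma 5.1.**

1. *A run consists of an expanding piece, where $y>0$ and the weights decrease, followed by a contracting piece, where $y\le0$ and they increase. Either may be empty. A non-empty expanding piece starts at the left end of the core, and a non-empty contracting piece lasts until its right end.*
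2. *A piece along which $\theta$ advances by a fixed positive amount changes the weight by a factor at least $e^{c/\eta}$.*
3. *A transit climbs at most $l_0$ levels and has $O(\eta^{-1/3})$ returns. Its weights vary by a factor $\mathrm{poly}$.*
4. *Cut the orbit at the minimum of the weight in each long run. Each resulting block consists of boundedly many transits, at most one contracting piece and at most one expanding piece. If both pieces occur, the contracting one comes first and they lie in consecutive levels.*

*Proof.* In the core, $\mu\le-c\eta^{2/3}$. By (5.4) and monotonicity, the part $y\le0$ of the strip is forward invariant there. This gives (1).

At a fixed distance from the ends of the wall, $\mu\le-c$. There an orbit crosses a fixed neighborhood of $y=0$ downward in boundedly many steps and does not come back. This gives (2).

Outside the core, $y$ increases by at least $cy^2$ whenever $|y|\ge C\eta^{1/3}$. It increases by at least $c(\eta^{2/3}+y^2)$ except during the $O(\eta^{-1/3})$ steps in which $\theta$ is within $\eta^{2/3}$ of an end of the wall. So a transit spends $O(\eta^{-1/3})$ steps in each level. Each dyadic range of $|y|$ above $C\eta^{1/3}$ contributes $O(1)$ to $\sum|y_j|$, and so do all the other steps together. Hence $\sum|\log G_x|=O(\log\frac1\eta)$. The bound on the number of levels follows from the choice of $l_0$. This gives (3).

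By (1), every piece touches an end of its core, and successive runs lie in different levels. By the choice of $d$, two ends of walls in nearby levels can be within $10d$ of each other in only one way: they are the right end in level $l$ and the left end in level $l+1$. So there are at most two short runs between long ones. The pieces of a block then touch ends which are within $3d$ of each other, and (4) follows. ∎

A pair of pieces as in (4) is called a *junction*. We study a junction in the coordinates of its lower level, continuing with $G$ and not applying $H^{-1}$. This shifts the later return times by $N'$ and changes their weights by a bounded factor.

### 5.2. Passage through a fold

In the next lemma sums run over the steps of a $G$-orbit, and $w$ is the weight at the end of the step. Thus $\sum wG_\theta=A$ and $\sum wG_\sigma=B\,d\tau/d\sigma$. Let $k^u,k^s>0$ be the limiting values of $G_\sigma/|G_\theta|$ at $(\theta_+,x^u)$ and $(\theta_+,x^s)$. Note that $G_\theta$ is positive at the first point and negative at the second.

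**Lemma 5.2.** *There is $C_1$ with the following property. Let $\theta=\theta_++o(1)$, let $x$ lie in a fixed compact subset of $(x^u,x^s)$, and normalize the weight at $(\theta,x)$ to be one. Consider a segment ending at $(\theta,x)$ which starts in the preceding contracting piece and gains a factor at least $\eta^{-C_1}$ in weight along that piece. Then*
$$
\eta\sum wG_\theta=X^u(x)+o(1),\qquad\eta\sum wG_\sigma=k^uX^u(x)+o(1).
$$
*For a segment which starts at $(\theta,x)$, ends in the next expanding piece and loses such a factor along it,*
$$
\eta\sum wG_\theta=-X^s(x)+o(1),\qquad\eta\sum wG_\sigma=k^sX^s(x)+o(1).
$$

*Proof.* We prove the first assertion; the second follows by reversing time. Along the orbit,
$$
D_{j+1}=\bar G_xD_j+\eta\bar G_\theta,
$$
where bars denote averages over the segment joining two consecutive points. Define weights $\bar w$ using $\bar G_x$ in place of $G_x$. Then
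$$
\bar w_{j+1}D_{j+1}-\bar w_jD_j=\eta\,\bar w_{j+1}\bar G_\theta. \tag{5.5}
$$

Fix a small $s>0$. Let $i$ be the first time with $\theta_i\ge\theta_+-s^2$ and $y_i\ge-Cs$, and let $k$ be the first time with $y_k\ge s$. By (5.4), time $i$ comes $O_s(1)$ steps after either the start of the segment or the passage of $\theta_+-s^2$. So the weight still gains a factor at least $c_s\eta^{-C_1}$ in the contracting piece after time $i$, by assumption or by Lemma 5.1(2). If $C_1$ is large, Lemma 5.1(3) shows that all weights up to time $i$ are $o(1)$. These $O(1/\eta)$ steps contribute $o(1)$ to both expressions. So do the $O_s(1)$ steps after time $k$.

On $[i,k]$ the orbit is $O(s)$-close to the fold, so $\bar G_\theta>0$. By (5.5), $D$ changes sign at most once. Therefore $\sum(|D_j|+\eta)=O(s)$. If we normalize $\bar w_k=w_k$, then $\bar w=w(1+O(s))$ on $[i,k]$. Summing (5.5) gives
$$
\eta\sum wG_\theta=w_kD_k(1+O(s))+o(1)=X^u(x)(1+O(s))+o(1).
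$$
Also $G_\sigma/G_\theta=k^u+O(s)$ on $[i,k]$. Now let $s\to0$. ∎

We next define the attracting and repelling slow curves. Let $m=\lfloor d/\eta\rfloor$. Let $x=U(\theta,\sigma)$ be the image under $G^m$ of the line $x=\bar x-s_0/2$. Let $x=S(\theta,\sigma)$ be the image under $G^{-m}$ of the line $x=H_0(\bar x+s_0/2)$. We use these curves only near $\theta_+$.

Fix a point $x^*$ between the strip and its $H$-image. The estimates of Lemma 5.1 within a single level hold for all $\sigma$ near $\sigma_1$. They show that $U-x^*$ changes sign at $\theta_+(\sigma)+o(1)$, and that $S-x^*$ changes sign at $\theta_-(\sigma)+\beta+o(1)$. These two curves in the $(\theta,\sigma)$-plane cross transversally at $\sigma_1$. By the Poincaré–Miranda theorem there is a point $(\theta^*,\sigma^*)=(\theta_+,\sigma_1)+o(1)$ at which $U=S=x^*$.

Normalize $t^u(x^*)=t^s(x^*)=0$, and write
$$
\theta=\theta^*+\eta\varphi,\qquad\sigma=\sigma^*+\eta\zeta.
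$$
By (4.1), Lemma 5.2 computes the partial derivatives of $U$ and $S$. Integrating them gives
$$
t^u(U)\to\varphi+k^u\zeta,\qquad t^s(S)\to\varphi-k^s\zeta\qquad\text{in }C^1\text{ on compact sets.} \tag{5.6}
$$
In the limit, the curves meet at height $x$ exactly when $\Delta(x)=(k^u+k^s)\zeta$. At such a point
$$
\partial_\varphi(U-S)=X^u(x)-X^s(x),\qquad\partial_\zeta(U-S)>0.
$$

By (5.2) we can choose $\zeta_1<\zeta_2$ such that $(k^u+k^s)[\zeta_1,\zeta_2]$ consists of attained regular values of $\Delta$. Shrink this interval and choose $\varphi_0$ so that the limiting curves do not meet at $\varphi=\varphi_0$ or $\varphi=\varphi_0+1$. We obtain two facts.

* For $\varphi\in[\varphi_0,\varphi_0+1]$ and $\zeta$ near $[\zeta_1,\zeta_2]$, the set $\{U=S\}$ consists of boundedly many arcs with $|d\tau/d\theta|\asymp n^{-3}$. The sign of each arc, in the sense of §4, is that of $X^u-X^s$.
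* The length $\mathfrak f(\zeta)$ of the limiting set $\{\varphi\in[\varphi_0,\varphi_0+1]:U>S\}$ satisfies $\mathfrak f(\zeta_1)<\mathfrak f(\zeta_2)$.

From now on $\zeta$ is near $[\zeta_1,\zeta_2]$. When a $G$-orbit passes the right end of a wall, its *marked time* is the step at which $\varphi\in[\varphi_0,\varphi_0+1)$.

**Lemma 5.3.** *Let $\delta$ be comparable to a fixed, sufficiently high power of $\eta$. If the weight gains a factor at least $1/\delta$ along a contracting piece, then $|x-U|\le\mathrm{poly}\cdot\delta$ at the marked time at the end of its wall. If it loses such a factor along an expanding piece of the next level, then $|x-S|\le\mathrm{poly}\cdot\delta$ at that time. The exponent in $\mathrm{poly}$ does not depend on $\delta$.*

*Proof.* Compare the orbit with the one which defines $U$ over the same phases, starting when both are in their contracting pieces. By convexity their distance satisfies $d_{j+1}\le d_j(1-cd_j)$. Hence $\sum d_j=O(\log\frac1\eta)$, and the distortion between them is $\mathrm{poly}$.

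Along one of the two orbits the derivative is at most $\delta$, by assumption or by Lemma 5.1(2). So their distance at the end of the core is at most $\mathrm{poly}\cdot\delta$. By Lemma 5.1(3) it grows by a factor $\mathrm{poly}$ up to the marked time, with negligible distortion since $\delta$ is so small. The assertion about $S$ follows by reversing time. ∎

### 5.3. The initial scale

Let $\tau_1<\tau_2$ be the drifts corresponding to $\zeta_1,\zeta_2$.

**Lemma 5.4.** *There are $C_2$ and $p\ge p_*$ with the following property. Put $r_0=\lceil\eta^{-C_2}\rceil$. For every sufficiently large $\Lambda$ and all large $n$ in our sequence, a minimal cover of $[\tau_1,\tau_2]$ by consecutive rows of length $\delta_0$ is $(r_0,\delta_0)$-good, with $c_0\ge2/M_0$ and $\lambda_0r_0\ge c/\eta$.*

*Proof.* Choose $C_2$ so that $r_0$ exceeds the length of any block together with its adjacent runs. Write $\delta=\delta_0$. Call a block, or a subsegment of a block, *deep* if it contains a junction whose two pieces both change the weight by a factor at least $1/\delta$ within it.

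If it is not deep, Lemma 5.1 shows that all its weights are at most $\mathrm{poly}\cdot\delta^{-1}$ times the sum of its two end weights. The same bound then holds for $|A|$ and $B$.

If it is deep, Lemma 5.3 gives $|U-S|\le\mathrm{poly}\cdot\delta$ at the marked time. So the marked phase is within $\mathrm{poly}\cdot\delta$ of one of the arcs, and we give the junction the sign $\pm$ of that arc. By Lemma 5.2, the part running from the start of the contracting piece to the end of the expanding piece satisfies $\pm A\ge cn^{-3}B$. The remaining weights are at most $\mathrm{poly}$ times the end weights.

Define $Z^\pm(I)$ as the union of the translates by $j\alpha$, $|j|\le r_0$, of the set of phases which are this close to an arc of sign $\pm$ for some $\tau\in I^+$. Then (G) holds for a suitable $p$.

Consider a segment $[i,k]$ avoiding $Z^\mp(I)$. Summing over its blocks gives
$$
\pm A\ge cn^{-3}B-\mathrm{poly}\cdot\delta^{-1}\Big(w_i+w_k+\sum_{\text{cuts }j}w_j\Big).
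$$
If a long run lies inside the segment, the weight at its cut is at most $e^{-c/\eta}$ times its largest weight. If it contains an end of the segment, that weight is at most $\mathrm{poly}\cdot(w_i+w_k)$. So the last sum is at most $e^{-c/\eta}B+\mathrm{poly}\cdot(w_i+w_k)$. This proves (S) with $c_0\asymp n^{-3}$.

If $\theta_0\notin Z(I)$, the block containing time $0$ is not deep. Therefore
$$
w_0\le\mathrm{poly}\cdot\delta^{-1}e^{-c/\eta}\max_{|j|\le r_0}w_j,
$$
which gives (R). None of the exponents in $\mathrm{poly}$ depends on $\Lambda$, so neither does $p$. ∎

We must still rule out that $[\tau_1,\tau_2]$ lies in a single tongue.

**Lemma 5.5.** *For large $n$, $\rho(\tau_2)-\rho(\tau_1)\ge c\eta/N^2$.*

*Proof.* Put $k=\lceil N\eta^{-2}\rceil$ and fix $\tau=\tau_i$, $i\in\{1,2\}$. Given $\theta$, start a $G$-orbit at the bottom of a level between $0$ and $l_0$ whose wall has $\theta$ in its middle third. Follow it for $k$ steps. Outside a set of $\theta$ of measure $O(1/(kN))$, all its marked phases are at distance at least $(kN)^{-2}$ from the arcs. We consider such $\theta$.

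The orbit begins with a long contracting piece. Apply Lemma 5.3 with a very high power of $\eta$. At the marked time the orbit lies on the same side of $S$ as $U$ does, at distance at least $1/\mathrm{poly}$ from $S$. By the same lemma and Lemma 5.1(2), $\theta$ advances by only $o(1)$ along any expanding piece in the next level. There are two cases.

If $U<S$, the orbit stays below the orbit defining $S$. So it begins a long contracting piece in the next level. Up to the next marked time it climbs one level, and $\theta$ advances by $\beta+o(1)$.

If $U>S$, it keeps $y>0$ and leaves the next level. By the definition of $l_1$ and $d$, it begins a long contracting piece $l_1$ levels above the original one. Up to the next marked time, $\theta$ advances by $\beta'+o(1)$.

In the two cases the marked phase $\varphi$ changes modulo $1$ by $-\beta_n/\eta$ and $-(l_1\beta_n-m_1)/\eta$ respectively. By Proposition 3.2(1), the marked phases form an $o(1)$-pseudo-orbit of a fixed irrational rotation. By unique ergodicity, the second case has frequency $\mathfrak f_i+o(1)$, where $\mathfrak f_i=\mathfrak f(\zeta_i)$. Hence the orbit climbs $(\mathfrak v_i+o(1))\eta k$ levels, where
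$$
\mathfrak v_i=\frac{1-\mathfrak f_i+l_1\mathfrak f_i}{(1-\mathfrak f_i)\beta+\mathfrak f_i\beta'}.
$$
Since $l_1>1$ and $\beta'<\beta$, we have $\mathfrak v_1<\mathfrak v_2$.

Let $j_1<j_2$ be the integers nearest to the points which trisect $[\mathfrak v_1\eta k,\mathfrak v_2\eta k]$. The displacement of our initial point under $H^{-j_1}G^k$ at $\tau_1$ is at most $C$. Under $H^{-j_2}G^k$ at $\tau_2$ it is at least $-C$. For the exceptional $\theta$ these displacements are $O(kN)$. So (1.2) gives
$$
k\rho_G(\tau_1)-j_1\rho_H(\tau_1)\le C,\qquad k\rho_G(\tau_2)-j_2\rho_H(\tau_2)\ge-C.
$$
Subtract, and use (5.3) and the monotonicity of $\rho_H$:
$$
kN\big(\rho(\tau_2)-\rho(\tau_1)\big)\ge\frac{j_2-j_1}N-2C\ge\frac{c\eta k}N.\qquad∎
$$

### 5.4. Proof of Theorem 1.1

Fix $0<|b|<b_0$. Increase $p$, if necessary, so that $c\eta/N^2\ge1/M_0$. For every large $\Lambda$, Lemmas 5.4 and 5.5 verify the hypotheses of Proposition 4.1 for all large $n$ in our sequence. The intervals $X_0$ lie to the right of the point $\tau_*(b)$ of Lemma 3.1 and converge to it. Hence every right neighborhood of $\tau_*(b)$ contains strange drifts of dimension at least $1-p/\Lambda$, whose rotation numbers have positive measure. Let $\Lambda\to\infty$.

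At $\tau_*(b)$ the map $\tilde g$ has an invariant curve, so $\rho=P/Q$. On $X_0$, the map $\tilde g=H^qG^{-1}$ has translation number $q\rho_H-\rho_G>0$. Thus $\tau_*(b)$ is the right endpoint of the tongue. ∎

**Proof of Corollary 1.1.** The interval $I$ contains the right endpoint of some unforced tongue. Since $\tau_*(b)$ is continuous, the first assertion follows from Theorem 1.1.

Suppose that $\tau$ is strange and that conjugates of $F$ converge in $C^1$ to $(\theta,x)\mapsto(\theta+\alpha,k(x))$. Each conjugate has an invariant measure of exponent at most $-\lambda$, so the circle diffeomorphism $k$ has one too. Then $k$ has a hyperbolic attracting periodic orbit. For nearby skew products this orbit persists as a continuous invariant graph. So $F$ has such a graph, and $\rho\in\mathbb Q+\mathbb Q\alpha$, a contradiction. ∎

## 6. Appendix: Proof of Lemma 3.1

This is the quasi-periodic saddle-node normal form; compare [BHTB]. Write $\tilde\alpha=Q\alpha$ and denote the fiber maps of $\tilde g$ by $\tilde g_\theta$. We first find $(u,\tau)$ for which the errors
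$$
E_1=\tilde g_\theta(u(\theta))-u(\theta+\tilde\alpha),\qquad E_2=\int\log\tilde g_\theta'(u(\theta))\,d\theta
$$
both vanish. At $(u,\tau)=(\xi_1,\tau_0)$ they are $O(b)$.

Given an approximate solution, solve a cohomological equation to write
$$
\tilde g_\theta'(u(\theta))=e^{E_2}\frac{z(\theta+\tilde\alpha)}{z(\theta)},\qquad\int\log z=0.
$$
Replace $(u,\tau)$ by $(u+z\phi,\tau+t)$, where
$$
\phi(\theta+\tilde\alpha)-\phi(\theta)=\frac{E_1+t\,\partial_\tau\tilde g_\theta(u(\theta))}{z(\theta+\tilde\alpha)}.
$$
Choose $t$ so that the right side has mean zero. Choose the mean of $\phi$ so that the linearized equation for $E_2$ holds. Both choices are possible, because $z$ is close to $1$, $\partial_\tau g(\xi_1)>0$ and $g''(\xi_1)>0$.

If the errors are at most $e$ on a complex strip, the new errors are at most $Cs^{-C}e^2$ on a strip narrower by $s$. For small complex $b$, this Newton scheme therefore converges on a fixed strip, holomorphically in $b$. Call the limit $(u,\tau_*(b))$.

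In the coordinate $x=u(\theta)+z(\theta)y$, with $t=\tau-\tau_*(b)$, the fiber maps become $y\mapsto y+O(|t|+|y|^2)$. Four further cohomological equations make the coefficients of $t$, $y^2$, $ty$ and $y^3$ independent of $\theta$. After scaling $y$ we obtain
$$
y\mapsto y+\varepsilon^2+y^2+c'\varepsilon^2y+cy^3+O(|\varepsilon|^4+|y|^4),\qquad t=\kappa(b)\varepsilon^2,
$$
with $\kappa(b)>0$ for real $b$. A translation of $y$ by a multiple of $\varepsilon^2$ makes $c'=c$. Every step respects the symmetry $(\theta,b)\mapsto(\theta+\frac12,-b)$, so $\tau_*$ and $\kappa$ are even. ∎
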